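\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[comma,sort&compress]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathsf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\fc}{\mathfrak c}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Laplacian of Liouville quantum gravity in 4 dimensions]{The Laplacian and the Brownian motion of Liouville quantum gravity in 4 dimensions}
\author{Claude}
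\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the Dirichlet energy, the Laplacian and the intrinsic Brownian motion of the random geometry defined by the 4-dimensional Gaussian Free Field, in the whole subcritical phase. For every $\gamma\in(0,\sqrt8)$, scale covariance selects an exponent $\beta(\gamma)$. We prove that the renormalized energies $\int e^{\beta h_n}|\nabla u|^2$ converge in probability as the cut-off is removed. The limit is a strongly local regular Dirichlet form on $L^2$ of the Liouville measure, and the associated stationary diffusions converge. Earlier convergence results for log-correlated conductances require weak disorder.
\end{abstract}

\maketitle

\section{Introduction}

In Liouville quantum gravity (LQG) the exponential of a log-correlated Gaussian field $h$ plays the role of the conformal factor of a Riemannian metric. Since $h$ is only a distribution, each object attached to this metric needs its own renormalization. The volume is the multiplicative chaos of \cite{Kah}. In dimension 4 it was studied by \cite{CJ}, and \cite{CH} computed the dimension of the thick points which carry it. The distance was constructed in the plane by \cite{DDDF} and \cite{GM}. In higher dimensions, subsequential limits were obtained and studied by \cite{DGZ} and \cite{CZ}.

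A third object is the Dirichlet energy. Together with the volume it determines the Laplacian, the heat flow and Brownian motion. In the plane it does not depend on the conformal factor, so Liouville Brownian motion is a time change of the Euclidean one \citep{Ber,GRV}. Time changes have also been constructed in higher dimensions \citep{DHKS,BG}. However, in dimension 4 the metric $e^{2\phi}|\mathrm dx|^2$ has energy $\int e^{2\phi}|\nabla u|^2$, and its Brownian motion is not a time change. To do analysis on 4-dimensional LQG one has to give a meaning to $\dv(e^{\beta h}\nabla u)$.

This is a homogenization problem with disorder on all scales and no separation between them. On the planar lattice, \cite{BDG} estimated its effective resistances and \cite{DW} proved tightness at high temperature. The closest work to ours is that of \cite{ABK}. They prove, in every dimension and at weak disorder, that a Brownian particle in a log-correlated potential has a unique scaling limit.

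In this article we treat dimension 4 without a smallness assumption. Theorem~\ref{main} constructs the energy for every subcritical value of the LQG parameter, and Theorem~\ref{diff} constructs the Brownian motion. There are two main steps.

The first is to show that conductance times resistance stays bounded as the cut-off is removed. We use coarse-grained quantities modelled on those of \cite{AK}, but we do not perturb around constant coefficients. Instead we show that if the product were large, then the current through a spherical condenser would be close to its mean, which is known by symmetry, and this would force the resistance to be small. The concentration comes from a Poincar\'e inequality in the disorder, as in \cite{GO}.

The second step is uniqueness. We follow the plan of \cite{GM}: two limits are comparable, and the best constant can be improved by adding bump functions to the field. We make one modification at a time and sum first moments, in the manner of \cite{vdBK}. Our bump function is a thin, highly conducting wire. That such wires couple distant regions is well known in homogenization, see \cite{CES}.

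The paper is organized as follows. Section~\ref{sec:model} contains the model and the results, and Section~\ref{sec:est} some estimates on coarse-grained conductances. The proof of Theorem~\ref{main} occupies Sections~\ref{sec:tight}--\ref{sec:uni}, and Theorem~\ref{diff} is proved in Section~\ref{sec:diff}. Deterministic elliptic estimates are proved in the Appendix.

\section{GFF model and statement of the main results}\label{sec:model}

To avoid conditions at infinity we work on a flat torus $\T=(\R/\ell_0\mathbb Z)^4$, where $\ell_0\geq20$ is any integer. We write $D(x,r)$ for open balls and $D_r=D(0,r)$. Let $W$ be a white noise on $\T\times(0,1]$. Let $\kappa\geq0$ be smooth, radial and supported in $D_{1/2}$, with $\int\kappa^2=1$. As in \cite{DGZ}, set
\[
h_n(x)=\int_{2^{-n}}^1\int_\T\kappa\Big(\frac{x-y}t\Big)t^{-5/2}\,W(\mathrm dy,\mathrm dt).
\]
This field is smooth, has variance $n\log2$, and converges to a log-correlated field $h$. For $0<\gamma<\sqrt8$ the measures $\mu_n=2^{-n\gamma^2/2}e^{\gamma h_n}\mathrm dx$ converge a.s.\ to the LQG measure $\mu$, which has full support \citep{Kah,RV}.

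For a positive function $a$ and disjoint closed sets $K_0,K_1$, the \emph{capacity} is the minimum of $\int a|\nabla v|^2$ over functions with $v=i$ on $K_i$. The minimizer is the \emph{equilibrium potential}. For $\beta>0$ let $\Capa_n$ be the capacity between $D_2^c$ and $\overline{D_1}$ for $a=e^{\beta h_n}$, and put
\[
\fc_n=\exp(\E\log\Capa_n),\qquad a_n=\fc_n^{-1}e^{\beta h_n},\qquad\cE_n(u)=\int_\T a_n|\nabla u|^2 .
\]
Let $L^p_0$ denote the functions of mean zero in $L^p(\T,\mathrm dx)$.

\begin{theorem}\label{main}
There is $\beta_c\in[\sqrt{12}-\sqrt8,\sqrt8-2]$ such that the following holds.
\begin{enumerate}
\item[(a)] For $\beta<\beta_c$ we have $\fc_{n+1}/\fc_n\to2^{\beta Q(\beta)-2}$, where $Q$ is a decreasing homeomorphism of $(0,\beta_c)$ onto $(\sqrt8,\infty)$. Hence for every $\gamma\in(0,\sqrt8)$ there is a unique $\beta(\gamma)<\beta_c$ with
\[
Q(\beta(\gamma))=\frac4\gamma+\frac\gamma2 .
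\]
\item[(b)] For $\beta<\beta_c$ there is a quadratic form $\cE(u)=\int\mathrm d\Gamma(u)$, with domain $\cF\subset L^{4/3}(\T)$ and energy measures $\Gamma(u)$, which is a measurable function of $h$ and has the following property. For every continuous, possibly random, function $f$, the inverse of $-\dv(e^{\beta f}a_n\nabla\,\cdot\,)$ converges in probability, in operator norm from $L^4_0$ to $L^{4/3}_0$, to the Green operator of $\int e^{\beta f}\mathrm d\Gamma(u)$.
\item[(c)] Almost surely, $\cE$ vanishes only on constants, $\Gamma(u)$ vanishes on open sets where $u$ is constant, and $\cF\cap C(\T)$ is dense in $\cF$ and in $C(\T)$.
\end{enumerate}
\end{theorem}

Let $\mathbf P_n$ be the law, given the field, of the diffusion with Dirichlet form $\cE_n$ on $L^2(\mu_n)$, started from $\mu_n/\mu_n(\T)$.

\begin{theorem}\label{diff}
Let $\gamma\in(0,\sqrt8)$ and $\beta=\beta(\gamma)$. Almost surely $(\cE,\cF\cap C(\T))$ is closable in $L^2(\mu)$, and its closure is a conservative, strongly local, regular Dirichlet form. If $\mathbf P$ is the law of the associated stationary diffusion, then $\mathbf P_n\to\mathbf P$ in probability, for the weak topology of measures on $C([0,\infty),\T)$.
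\end{theorem}

The generator of this form is the Laplacian of the title.

\begin{remark}
Under $x\mapsto x/2$ the cut-off $n+1$ becomes $n$, and the energy acquires the factor $\fc_n/(4\fc_{n+1})\to2^{-\beta Q(\beta)}$. The measure acquires the factor $2^{-\gamma(4/\gamma+\gamma/2)}$. Thus $\beta(\gamma)$ is the exponent for which both obey the same change of coordinates $h\mapsto h(\cdot/2)-Q\log2$. We shall see that $|\beta Q-2|\leq\beta^2/2$. So $\beta(\gamma)=\gamma/2+O(\gamma^3)$, in agreement with the value $\gamma/2$ for smooth metrics.
\end{remark}

\begin{remark}
The field of \cite{CJ} and \cite{CH} has covariance proportional to $(I-\Delta)^{-2}$. Normalize its periodic version like $h$ and build both fields from the same Fourier modes. The coefficients of the difference have standard deviation $O(|\xi|^{-4})$, so that field equals $h+f$ with $f$ continuous, and it is covered by Theorem~\ref{main}(b). The proof of Theorem~\ref{diff} applies unchanged to $h_n+f$. The range of parameters for the measure in those papers is $\gamma<1$ in our units.
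\end{remark}

\begin{remark}
The proof of Theorem~\ref{diff} only uses $\beta<\beta_c$ and
\begin{equation}\label{pair}
\beta Q(\beta)<4+\beta\gamma-\gamma^2/2 .
\end{equation}
This also holds when $\gamma=\beta$, which is the Brownian particle in a potential. We do not treat other dimensions, individual starting points, or covariance under general conformal maps.
\end{remark}

\section{Coarse-grained conductances and some estimates}\label{sec:est}

\subsection{Deterministic bounds}
Let $a$ be a positive continuous coefficient and $\cE(u;V)=\int_Va|\nabla u|^2$. \emph{Harmonic} always refers to $\dv(a\nabla\cdot)$. Suppose that $w$ is harmonic in $V\setminus H$ and vanishes on the closed, possibly empty, set $H$. For a cut-off function $\psi$ supported in $V$, testing with $\psi^2w$ gives
\begin{equation}\label{cacc}
\cE(\psi w)=\int w^2a|\nabla\psi|^2 .
\end{equation}

Let $\Box=[0,1]^4$. Let $\cB_k$ be the dyadic cubes of side $2^{-k}$, and $\cB_k^+$ the cubes of that side with corners in $2^{-k-1}\mathbb Z^4$. We write $u_B$ for the Lebesgue average of $u$ on $B$, and $u^{(k)}$ for the function equal to $u_B$ on each $B\in\cB_k$. For a cube $B$ of side $\ell$ define
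\[
A(B)=\sum_{i=1}^4\min_{u\in x_i+H^1_0(B)}\frac{\cE(u;B)}{|B|},\qquad
R(B)=\sum_{B'\text{ child of }B}\ \sup_u\frac{\ell^2(u_{B'}-u_B)^2}{\cE(u;B)} .
\]
Let also $\hA(B)=\sum_{l\geq0}2^{-l}A^l(B)$, where $A^l(B)$ is the average of $A$ over the subcubes of $B$ of generation $l$. These quantities are invariant under dilations of space. They are monotone and homogeneous in $a$, of degree $1$ for $A,\hA$ and $-1$ for $R$. If $B'$ is a child of $B$ then $\hA(B')\leq32\hA(B)$. By definition,
\begin{equation}\label{haar}
|u^{(k+1)}-u^{(k)}|^2\leq2^{2k}R(B)\,\cE(u;B)\quad\text{on }B\in\cB_k .
\end{equation}
We say that a vector field $j$ \emph{represents} the functional $u\mapsto\int_\Box j\cdot\nabla u$.

\begin{lemma}\label{det}
\begin{enumerate}
\item[(a)] $A(B)$ and $\hA(B)$ are at most their averages over the subcubes of any generation.
\item[(b)] If $j_1,\dots,j_{16}$ represent the functionals $u_{B'}-u_\Box$, with $B'$ a child of $\Box$, then
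\[
R(\Box)\leq C\sum_i\sum_{B\in\cB_k^+,\,B\subset\Box}R(B)\int_B|j_i|^2 .
\]
In particular $R(\Box)$ is at most $C$ times the average of these $R(B)$.
\item[(c)] For $B\in\cB_k$ there is $\psi_B$ with values in $[0,1]$, equal to $1$ on $B$ and to $0$ off $3B$, such that $\cE(\psi_B)\leq2^{-2k}\sum_{B'\in\cB_k,\,B'\subset3B}A(B')$.
\item[(d)] Let $\phi$ be a vector field with $|\phi|+\ell|\nabla\phi|\leq1$ on a cube $B$ of side $\ell$. There is $c_{B,\phi}\in H^1_0(B)$, linear in $\phi$, with $|c_{B,\phi}|\leq C\ell$ and $\int_Ba|\phi-\nabla c_{B,\phi}|^2\leq C|B|\hA(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Glue the minimizers of the subcubes.

(b) Given $u$, interpolate its averages on the cubes $b\in\cB_{k+1}$ by a smooth partition of unity, and add a bump in each $b$ to restore the averages. On $b$, the resulting function $\bar u$ satisfies $|\nabla\bar u|\leq C2^k\max|u_b-u_{b'}|$, where $b'$ touches $b$. Two touching cubes are children of one $B\in\cB_k^+$. Hence
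\[
|u_{B'}-u_\Box|=\Big|\int j_i\cdot\nabla\bar u\Big|\leq C\sum_B\Big(R(B)\int_B|j_i|^2\Big)^{1/2}\cE(u;B)^{1/2},
\]
and we apply Cauchy--Schwarz. The $j_i$ can be chosen bounded, since the difference of the averages on two cubes sharing a face is represented by a tent function times a coordinate vector.

(c) Let $t_i$ be the function of $x_i$ which is $1$ on the projection of $B$ and decreases linearly to $0$ on the two adjacent intervals. Replace it in each $B'\subset3B$ by the harmonic function with the same boundary values, and take the minimum over $i$.

(d) For a constant vector $e$, let $c_{B,e}$ be $e\cdot x$ minus its harmonic replacement in $B$. Then $|c_{B,e}|\leq2\ell|e|$ by the maximum principle, and $\int_Ba|e-\nabla c_{B,e}|^2\leq|e|^2|B|A(B)$. Expand $\phi$ in dyadic martingale differences, which have size $O(2^{-l})$ at generation $l$, and sum the corresponding functions.
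\end{proof}

\subsection{Moments}
Put $h_{k,n}=h_n-h_k$. When the cut-off is $n$, we read $h_k$ as $h_n$ for $k>n$, and we read negative indices as $0$. The field $h_{k,n}$ is independent of $h_k$. Its restriction to a set depends only on the noise within distance $2^{-k-1}$ of that set. On sets of diameter at most $10$, $h_{k,n}(z+2^{-k}\cdot)$ has the law of $h_{n-k}$, and this law is invariant under Euclidean isometries.

If $B$ is a cube of side $2^{-k}$, then $\osc_Bh_k$ and $2^{-k}\sup_B|\nabla h_k|$ have Gaussian tails, uniformly in $k$. Tilting by $h_k(x)$, $x\in B$, changes them by a bounded amount. Thus
\begin{equation}\label{gauss}
\E\exp\big(th_k(x)+t'\osc_Bh_k\big)\leq C_{t,t'}2^{kt^2/2},
\end{equation}
and the same bound holds for $h_{j,k}$. In particular $\E\max|h_n|\leq\sqrt8\,n\log2+C$. Let $\omega_k$ be the largest oscillation of $h_k$ on a cube of $\cB_k^+$ in $\Box$. For every $\epsilon>0$ the probability of $\{\omega_k>\epsilon k\}$ decays superexponentially, and every moment of $e^{\omega_k}$ is $2^{o(k)}$. We also use that $2^{-k\beta^2/2}\int_\Box e^{\beta h_k}$ is bounded in $L^p$ for $p<8/\beta^2$ \citep{Kah,RV}.

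Let $\beta\leq0.83$. Let $A_n,\hA_n,R_n$ be the quantities of $\Box$ for $a=e^{\beta h_n}$. With $\|\cdot\|_p$ denoting moments, set
\[
U_n=\|A_n\|_8,\quad L_n=\|R_n\|_8,\quad\Theta_n=U_nL_n,\quad\theta(\beta)=2-\limsup_n\tfrac1n\log_2L_n .
\]

\begin{lemma}\label{mom}
Let $\beta^2/2<s<0.35$ and $\vartheta<\theta(\beta)$.
\begin{enumerate}
\item[(a)] $U_n\leq C2^{sk}U_{n-k}$, $L_n\leq C2^{sk}L_{n-k}$ and $L_n\|\hA_n\|_8\leq C\max_{j\leq n}\Theta_j$.
\item[(b)] For $k\le n$, $U_n\leq C2^{sk}\E A_{n-k}+C2^{(8s-7/2)k}U_{n-k}$, and likewise for $L,R$.
\item[(c)] For $k\leq n$, $L_n\leq C2^{(2-\vartheta)k}L_{n-k}$.
\item[(d)] $\Theta_n\geq c$, $|\theta(\beta)-2|\leq\beta^2/2$, and $\theta$ is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{det}, $A_n$ and $R_n$ are bounded by sums $C\sum_Bw_BY_B$ over cubes of side $2^{-k}$. Here $w_B=|B|\sup_Be^{\pm\beta h_k}$. The $Y_B$ are copies of $A_{n-k}$ or $R_{n-k}$, are independent of $h_k$, and split into boundedly many independent families. Since $9<8/\beta^2$, H\"older's inequality gives $\|\sum w_B\|_8\leq C\|e^{\beta\omega_k}\int_\Box e^{\beta h_k}\|_8\leq C2^{sk}$. Minkowski's inequality, conditionally on $h_k$, gives the first two bounds of (a). It also gives $L_n\|\hA_n\|_8\leq C\sum_l2^{-l+2sl}\Theta_{n-l}$.

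By \eqref{gauss}, $(\sum\E w_B^8)^{1/8}\leq C2^{(8s-7/2)k}$. So (b) is Rosenthal's inequality for nonnegative variables, applied conditionally on $h_k$.

Replace $x_1$ by harmonic functions in the cubes of $\cB_4$. The result is within $1/16$ of $x_1$, so $R(\Box)A^4(\Box)\geq1/64$. Hence $L_nU_{n-4}\geq c$. With (a), this gives $\Theta_n\geq c$ and $c2^{-sn}\leq L_n\leq C2^{sn}$, and thus the bounds on $\theta$. Changing $\beta$ to $\beta'$ changes $R_n$ by a factor at most $e^{|\beta-\beta'|\max|h_n|}$. Since $R_n\leq Ce^{\max|h_n|}$, the event $\{\max|h_n|>C'n\}$ contributes $O(2^{-n})$ to $L_n$ when $C'$ is large. So $\theta$ is Lipschitz, and (d) holds.

For (c), use in Lemma~\ref{det}(b) the fields $j_i$ which are optimal for $e^{\beta h_k}$. They satisfy $\sum_i\int e^{-\beta h_k}|j_i|^2=R_k$. Conditionally on $h_k$, Minkowski's inequality gives $L_n\leq C\|e^{\beta\omega_k}R_k\|_8L_{n-k}$. Splitting according to $\{\omega_k\leq\epsilon k\}$ shows that $\|e^{\beta\omega_k}R_k\|_8\le2^{o(k)}L_k$.
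\end{proof}

We define $\beta_c$ as the smallest $\beta>0$ with $\theta(\beta)=\sqrt8\,\beta$. By (d) it exists and lies in the interval stated in Theorem~\ref{main}. From now on $\beta<\beta_c$.

\section{Tightness in Theorem~\ref{main}}\label{sec:tight}

\begin{proposition}\label{contrast}
$\sup_n\Theta_n<\infty$.
\end{proposition}

\begin{proof}
We have $\theta>\frac52\beta^2+\frac12$. This follows from $\theta\geq2-\beta^2/2$ if $\beta\leq0.7$, and from $\theta>\sqrt8\beta$ if $0.7\leq\beta\leq0.83$. So we can fix $s,\xi,\vartheta$ with
\begin{equation}\label{param}
\beta^2/2<s<\xi<0.35,\qquad\max\{1,\ \sqrt8\beta,\ 2\xi+3s+\tfrac12\}<\vartheta<\theta .
\end{equation}
Suppose that $\Theta_n$ is unbounded.

\emph{Step 1: choice of the cut-off.} Let $n$ be such that $\Theta_n=\max_{j\leq n}\Theta_j$. Lemma~\ref{mom}(a) gives $U_{n-k}\leq\Theta_n/L_{n-k}\leq C2^{sk}U_n$, and similarly for $L$. As $9s<7/2$, the last term in Lemma~\ref{mom}(b) can be absorbed for a fixed large $k=k_0$. Put $m=n-k_0$, so that $U_m\asymp U_n$ and $L_m\asymp L_n$, and write $U,L,\Theta$ for $U_m,L_m,\Theta_m$. Along a sequence of such $m$ we have $\Theta\to\infty$ and
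\begin{equation}\label{record}
\begin{gathered}
\E A_m\geq cU,\qquad\E R_m\geq cL,\qquad L_{m-k}\|\hA_{m-k}\|_8\leq C\Theta,\\
L_{m-k}\leq C2^{sk}L,\qquad U_{m-k}\leq C2^{sk}U,\qquad U_{m-k}\leq C2^{(2-\vartheta)k}U .
\end{gathered}
\end{equation}
The last bound is for $k\leq m$ and uses Lemma~\ref{mom}(c).

For $g\in L^2(\Box)$ let $Z(g)=\sup_u|\int_\Box g(u-u_\Box)|/\cE(u;\Box)^{1/2}$. By \eqref{haar},
\begin{equation}\label{Zhaar}
Z(g^{(k+1)}-g^{(k)})\leq2^{-k}\Big(\sum_{B\in\cB_k}R(B)\int_B|g^{(k+1)}|^2\Big)^{1/2}.
\end{equation}
Write $Z_m$ when $a=e^{\beta h_m}$. Then $\E R(B)\leq C2^{2sk}L$ for $B\in\cB_k$, so $\E Z_m(f)\leq CL^{1/2}\|f\|_{L^2}$ for deterministic $f$. Therefore
\[
\mathcal N=\{f\in L^2(\Box):\E Z_m(f)=o(L^{1/2})\}
\]
is a closed subspace, and it contains the constants. We shall prove that it is the whole space. Then $\E R_m^{1/2}=o(L^{1/2})$. Since $\|R_m\|_8=L$, this gives $\E R_m=o(L)$, which contradicts \eqref{record}.

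\emph{Step 2: small shells conduct.} Let $w_i$ be the harmonic replacement of $x_i$ in the cubes of $\cB_l$. For $\delta<2^{-l-1}$, cover $\partial\Box$ by finitely many balls $D(z,\delta)$ centred on $\partial\Box$. Let $\psi$ be the maximum of their equilibrium potentials in $D(z,2\delta)$. Use $\psi w_i$ as a competitor for $A_m$. The cubes touching $\partial\Box$ contribute at most $C2^{-l+2sl}U$ to the expectation, and this is less than $\frac12\E A_m$ for a fixed large $l$. So for all small $\delta$ the shell $D(z,2\delta)\setminus\overline{D(z,\delta)}$ has expected capacity at least $c_\delta U$.

Fix such a shell $V\subset\Box$ and $\chi\in C_c^\infty(V)$. Constants may now depend on them. We claim that
\begin{equation}\label{claim}
f:=\nabla\chi\cdot\frac{x-z}{|x-z|^4}\in\mathcal N .
\end{equation}
This suffices. Indeed, if $g\perp\mathcal N$ then $(x-z)\cdot\nabla g=0$ in every such shell. Varying $z$ gives $\nabla g=0$, and so $g=0$.

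\emph{Step 3: removing the coarse scales.} Fix a large $K$, let $m\geq K$, and mark by $\flat$ the quantities for $a^\flat=e^{\beta h_{K,m}}$. A capacity is a minimum of linear functionals of $a$. Also $Z(g)^2$ is the minimum of $\int a^{-1}|j|^2$ over representing fields $j$. Averaging over $h_K$ therefore gives, for deterministic $g$,
\begin{equation}\label{jensen}
\E Z_m(g)\leq2^{sK/2}\,\E Z^\flat(g),\qquad\lambda:=\E\cE^\flat(v)\geq c2^{-sK}U,
\end{equation}
where $v$ is the equilibrium potential of $V$ for $a^\flat$.

For $k\leq K$ and $B\in\cB_k$, $R^\flat(B)$ is at most $C$ times an average of order $2^{4(K-k)}$ finitely dependent copies of $R_{m-K}$. This average is within $C2^{-2(K-k)}L_{m-K}$ of its mean in $L^8$. The same applies to $\hA^\flat$. A maximum over the cubes of $\cB_k$ in $\Box$ costs a factor $2^{k/2}$ in $L^8$. Hence
\begin{equation}\label{max1}
\big\|\max_{\cB_k}R^\flat\big\|_8\leq CL_{m-K},\quad\big\|\max_{\cB_k}\hA^\flat\big\|_8\leq C\|\hA_{m-K}\|_8\qquad(k\leq3K/4).
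\end{equation}
For $k>K$ the field $h_{K,k}$ cancels in the product $R^\flat(B)\hA^\flat(B)$, up to its oscillation. So by \eqref{record} this product has $L^4$ norm at most $C\Theta$ for every $k$, and
\begin{equation}\label{max2}
\big\|\max_{\cB_k}R^\flat\hA^\flat\big\|_4\leq C2^k\Theta .
\end{equation}

Let $g=\nabla\chi\cdot a^\flat\nabla v$ and $k_1=\lfloor\xi K\rfloor$. The mean current $\E[a^\flat\nabla v]$ is radial and divergence free in $V$, and its flux is $\lambda$. Thus $\bar g:=\E g=-\lambda f/(2\pi^2)$, and
\begin{equation}\label{three}
c\lambda Z^\flat(f^{(k_1)})\leq Z^\flat(g)+Z^\flat(g-g^{(k_1)})+Z^\flat\big((g-\bar g)^{(k_1)}\big).
\end{equation}
Since $\int gu=-\int\chi a^\flat\nabla v\cdot\nabla u$, the first term has expectation at most $C\lambda^{1/2}$.

If $B\in\cB_k$, $k\geq k_1$, meets the support of $\chi$, then $B\subset V$ and we may subtract $\nabla c_{B,\nabla\chi}$ from $\nabla\chi$ in $\int_Bg$. So $|B|g_B^2\leq C\hA^\flat(B)\cE^\flat(v;B)$. By \eqref{Zhaar}, \eqref{max1} and \eqref{max2}, the second term has expectation at most
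\[
C\Big(\sum_{k\geq k_1}2^{-k}+\sum_{k>3K/4}2^{-k/2}\Big)(\Theta\lambda)^{1/2}\leq C2^{-\xi K}(\Theta\lambda)^{1/2}.
\]

\emph{Step 4: fluctuations of the current.} Let $B\in\cB_k$ with $k\leq k_1$, and $\phi=\mathbf 1_B\nabla\chi$. Let $w\in H^1_0(V)$ minimize $I=\int_Va^\flat|\phi-\nabla w|^2$. Lemma~\ref{det}(d), used in the cubes of $\cB_{k_1}$, gives $I\leq C|B|\max_{\cB_{k_1}}\hA^\flat$.

Perturb $\log a^\flat$ in a direction $\eta$. The derivative $\dot v$ lies in $H^1_0(V)$ and satisfies
\[
\int a^\flat\phi\cdot\nabla\dot v=\int a^\flat\nabla w\cdot\nabla\dot v=-\int\eta a^\flat\nabla v\cdot\nabla w .
\]
So the derivative of $\int_Bg$ is $\int\eta\sigma$, where $\sigma=a^\flat\nabla v\cdot(\phi-\nabla w)$. The covariance of $h_{K,m}$ is at most $\sum_{l=K}^m\mathbf 1\{|x-y|\leq2^{-l}\}$. The Gaussian Poincar\'e inequality gives
\[
\Var\int_Bg\leq C\,\E\sum_{l=K}^m\sum_{b\in\cB_l}\Big(\int_b|\sigma|\Big)^2\leq C\,\E\Big[I\sum_{l=K}^me_l\Big],\qquad e_l=\max_{b\in\cB_l}\cE^\flat(v;b).
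\]
Apply \eqref{cacc} to $v$ or to $1-v$, according to the boundary sphere near $b$, if any. This gives $\cE^\flat(v;b)\leq\cE^\flat(\psi_b)$. By Lemma~\ref{det}(c), \eqref{gauss} and \eqref{record}, for $2\leq q\leq8$,
\[
\|e_K\|_2\leq C2^{(1/2-\vartheta)K}U,\qquad\|e_l\|_2\leq C2^{(4/q+q\beta^2/2-\vartheta)l}U .
\]
For $q=\min\{8,\sqrt8/\beta\}$ we have $4/q+q\beta^2/2\leq\max\{1,\sqrt8\beta\}<\vartheta$. This is the role of subcriticality: even the thickest cubes have small capacity. As $e_l$ is nonincreasing, we can use the first bound for $l\leq C'K$ and the second beyond. So $\|\sum e_l\|_2\leq CK2^{(1/2-\vartheta)K}U$, and
\[
\Var g_B\leq C2^{4k}\|\hA_{m-K}\|_8\,K2^{(1/2-\vartheta)K}U .
\]
By \eqref{Zhaar} and \eqref{max1}, the third term in \eqref{three} has expectation at most
\[
C2^{\xi K}\big(\Theta K2^{(1/2-\vartheta)K}U\big)^{1/2}.
\]

Combining the three bounds with \eqref{jensen}, we obtain
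\[
L^{-1/2}\,\E Z_m(f^{(k_1)})\leq C\Big(2^{sK}\Theta^{-1/2}+2^{(s-\xi)K}+K^{1/2}2^{(2\xi+3s+1/2-\vartheta)K/2}\Big).
\]
Let $m\to\infty$ and then $K\to\infty$. Since $f^{(k_1)}\to f$ in $L^2$, \eqref{param} gives \eqref{claim}.
\end{proof}

\section{Subsequential limits}\label{sec:lim}

\subsection{Regularity}
For a coefficient $a$ on an open set $V$ put
\[
X(V)=\sum_{k\geq0}\Big(2^{-3k/2}\max_BR(B)\hA(B)+2^{-3k/2}\Big(\sum_B|B|R(B)^2\Big)^{1/2}+2^{-4k}\max_B\hA(B)\Big),
\]
where $B$ ranges over the cubes of $\cB_k^+$ contained in $V$. The next lemma is proved in the Appendix.

\begin{lemma}\label{ell}
Let $V'\Subset V$ be open and connected, or $V'=V=\T$. The constants below depend only on $V'$, $V$ and an upper bound for $X(V)$.
\begin{enumerate}
\item[(a)] $\|u-u_{V'}\|_{L^{4/3}(V')}^2\leq C\cE(u;V)$, and $\|u-u^{(k)}\|^2_{L^{4/3}(V')}\leq C2^{-k/2}\cE(u;V)$ for large $k$.
\item[(b)] There is $\psi$ equal to $1$ on $V'$ and compactly supported in $V$, with $0\le\psi\le1$ and $\cE(\psi)\leq C$. In (a) and (b), $C$ is linear in $X(V)$.
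\item[(c)] Let $\chi$ be smooth, and suppose that the cubes of $\cB_k$ meeting the support of $\nabla\chi$ lie in $V$. For $g\in H^1$ there is $T\in H^1$, equal to $\chi g$ off these cubes, with $\|T-\chi g\|_{L^1}\leq C\|\chi\|_{C^2}\|g\|_{L^1(V)}$ and
\[
\Big(\int a|\nabla T-\chi\nabla g|^2\Big)^{1/2}\leq C\|\chi\|_{C^2}\big(2^{4k}\|g\|_{L^1(V)}+2^{-k/4}\cE(g;V)^{1/2}\big).
\]
Here $C$ depends only on the bound for $X(V)$.
\item[(d)] A nonnegative subsolution $g$ in $V$ satisfies $\sup_{V'}g\leq C\|g\|_{L^1(V)}$. A harmonic function satisfies $\osc_{V'}u\leq C\cE(u;V)^{1/2}$.
\item[(e)] A nonnegative supersolution in $V$ which is at least $1$ on a quarter of $V'$ is at least $c$ on $V'$.
\end{enumerate}
\end{lemma}

By Proposition~\ref{contrast} and Lemma~\ref{mom}, $U_n\asymp1/L_n$ and $c2^{-sk}\leq U_n/U_{n-k}\leq C2^{sk}$. So for $a=e^{\beta h_n}/U_n$ and $B\in\cB_k^+$,
\begin{equation}\label{unif}
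\E A(B)\leq C2^{2sk},\quad\|R(B)\|_2+\|\hA(B)\|_2\leq C2^{3sk},\quad\|R(B)\hA(B)\|_4\leq C .
\end{equation}
It follows that $\sup_n\E X(\T)<\infty$. By Lemma~\ref{ell}(a,b), both $\Capa_n/U_n$ and its inverse have bounded expectation. Thus $\fc_n\asymp U_n$, all these bounds hold for $a_n$, and $\log(\Capa_n/\fc_n)$ is uniformly integrable.

A \emph{site} is a pair $(z,k)$, where $k\in4\mathbb N$ and $z$ is the centre of a cube of $\cB_{k+4}$. We write $r=2^{-k}$. The \emph{first $N$ sites of $x$} are those with $k\leq4N$ whose cube contains $x$. They satisfy $|x-z|\leq r/16$. Let $\cS=\{1<|y|<4\}$ and call $z+r\cS$ the shell of the site. In the coordinate $y=(x-z)/r$,
\begin{equation}\label{factor}
a_n=e^{\beta h_k(z)}\frac{\fc_{n-k}}{\fc_n}\,e^{g}\,\tilde a_{n-k},\qquad g(y)=\beta h_k(z+ry)-\beta h_k(z),
\end{equation}
where $\tilde a_{n-k}$ is locally a copy of $a_{n-k}$.

\begin{lemma}\label{good}
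There are $\epsilon_0,M_0>0$ with the following property. Attach to each site an event of probability at least $1-\epsilon_0$, determined by the noise within distance $r/2$ of its shell. Call the site \emph{good} if this event occurs and $g$ is $M_0$-Lipschitz on $D_4$. With probability at least $1-C2^{-N}$, at least $0.9N$ of the first $N$ sites of every point are good.
\end{lemma}

\begin{proof}
There are $C2^{16N}$ sequences of sites to consider. Fix the sequence of a point $x$. Its events depend on disjoint regions. So for small $\epsilon_0$, more than $N/20$ of them fail with probability at most $2^{-17N}$.

The Lipschitz constant of $g$ at level $k$ is at most $\sum_{l<k}2^{l-k}\eta_l$, where $\eta_l=2^{-l}\sup_{D(x,5\cdot2^{-l})}|\nabla h_{l,l+1}|$. The $\eta_l$ are independent with uniformly Gaussian tails. So $\sum_{l<4N}\eta_l\leq M_0N/20$ except with probability $2^{-17N}$, if $M_0$ is large. On this event at most $N/20$ of the Lipschitz constants exceed $M_0$.
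\end{proof}

We always include in the event of a site that $X(\cS)\leq M_1$ for $\tilde a_{n-k}$, with $M_1$ so large that this fails with probability at most $\epsilon_0/4$. Lemma~\ref{ell} then holds in the rescaled shell of a good site with deterministic constants. Call a set \emph{simple} if it is a finite union of closed balls and complements of open balls.

\begin{lemma}\label{equi}
There is a tight family of random integers $N_n$ with the following property. Let $a$ be within a factor $M$ of $a_n$, and let $u$ be harmonic in $V$ with $|u|\leq1$. On a compact subset of $V$, $u$ has a modulus of continuity depending only on the two sets, $M$ and $N_n$. If $V^c$ is simple, the same holds on $\overline V$, with dependence also on the modulus of the boundary values.
\end{lemma}

\begin{proof}
Let $N_n$ be the least integer from which on the conclusion of Lemma~\ref{good} holds. At a good site, Lemma~\ref{ell}(e) with $V'=\{3/2<|y|<5/2\}$ and the maximum principle give $\osc_{D(z,2r)}u\leq(1-c)\osc_{D(z,4r)}u$. Iteration proves the first claim.

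For $x\in\partial V$, let $b$ be the supremum of the boundary values in a small ball around $x$. Then $(u-b)_+$, extended by zero, is a subsolution in that ball. It vanishes on a quarter of $z+rV'$ at all sufficiently small sites of $x$. So its supremum decays in the same way. The same applies to $-u$.
\end{proof}

\subsection{The limit forms}
Take two sequences of cut-offs $n,n'\to\infty$, and mark the objects of the second by a prime. For continuous $w>0$ and bounded $f$ of mean zero let
\[
Y_n(w,f)=\sup_u\Big(2\int fu-\int wa_n|\nabla u|^2\Big).
\]
Consider, for both sequences, the variables $X(\T)$ and $N_n$, the indicators of good sites, and $Y_n(w,f)$ for countable dense sets of $w\in C(\T)$ and $f\in L^4_0$. These are tight. Passing to a subsequence and using Skorokhod's theorem, we may assume that they converge a.s., jointly with the noise. Then $Y_n(w,f)$ converges for all $w,f$. Later we add countably many tight variables to this list, which does not change the law of the limit. By Borel--Cantelli, the limiting indicators satisfy the conclusion of Lemma~\ref{good} for all large $N$.

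Recall that $\cE_n$ \emph{$\Gamma$-converges} to $\cE$ if $\liminf\cE_n(u_n)\geq\cE(u)$ whenever $u_n\to u$ in $L^1$, and each $u$ has a \emph{recovery sequence} $u_n\to u$ with $\cE_n(u_n)\to\cE(u)$. Every sequence of nonnegative quadratic forms has a $\Gamma$-convergent subsequence, whose limit is a lower semicontinuous quadratic form \citep{DM}.

By Lemma~\ref{ell}(a), sequences of bounded energy and mean zero are precompact in $L^1$. So the limits of $Y_n(w,\cdot)$ determine any $\Gamma$-limit by Legendre duality. Hence $\int wa_n|\nabla u|^2$ $\Gamma$-converges to a form $\cE^w$. Write $\cE=\cE^1$ and $\cF=\{\cE<\infty\}$. Lemma~\ref{ell}(a) passes to the limit, so $\cF$ modulo constants is a Hilbert space. Composition with a $1$-Lipschitz function does not increase $\cE$. The solutions of $-\dv(a_n\nabla u_n)=f$ form a recovery sequence for the solution of $\cE(u,\cdot)=\int f\,\cdot\,$. These \emph{Poisson solutions}, with $f$ bounded, are dense in $\cF$ modulo constants.

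\begin{proposition}\label{limit}
Almost surely, (a)--(c) hold. Moreover (d) holds.
\begin{enumerate}
\item[(a)] For $u\in\cF$ and any recovery sequence, $a_n|\nabla u_n|^2\mathrm dx$ converges weakly to a measure $\Gamma(u)$, and $\cE^w(u)=\int w\,\mathrm d\Gamma(u)$. If $u$ is constant on an open set $V$, then $\Gamma(u)(V)=0$.
\item[(b)] The equilibrium potentials of two disjoint nonempty simple sets converge uniformly and form a recovery sequence. Their limit minimizes $\cE$ among continuous functions with the same values on the two sets.
\item[(c)] $\cF\cap C(\T)$ is dense in $\cF$ and in $C(\T)$.
\item[(d)] For smooth $f$ there is a Gaussian variable $\mathsf N_f$, linear in $f$ and in $h$, with $\Var\mathsf N_f\leq C\|f\|_{H^2}^2$, such that for measurable $\Psi\geq0$,
\[
\E\big[\Psi(e^f\Gamma,e^f\Gamma')\,e^{-\mathsf N_f-\frac12\Var\mathsf N_f}\big]=\E\,\Psi(\Gamma,\Gamma').
\]
\end{enumerate}
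\end{proposition}

\begin{proof}
(a) A sequence $u_n\to u$ of bounded energy is a recovery sequence if and only if $\cE_n(u_n,g_n)\to0$ for all $g_n\to0$ of bounded energy. For necessity, expand $\cE_n(u_n+tg_n)$ and let $t\to0$. For sufficiency, take for $g_n$ the difference with a recovery sequence.

Let $u_n$ be a recovery sequence. Apply Lemma~\ref{ell}(c) to such $g_n$, with $k\to\infty$ slowly. For smooth $\chi$ it gives $\int\chi a_n\nabla u_n\cdot\nabla g_n=\cE_n(u_n,T_n)+o(1)\to0$. This extends to continuous $\chi$. So $u_n$ is a recovery sequence for every $\cE^w$, which proves the first claim.

If $u=0$ on $V$, take $\chi\in C_c^\infty(V)$ with $0\leq\chi\leq1$ and apply Lemma~\ref{ell}(c) to $u_n$. Then $u_n-T_n\to u$, with gradient $(1-\chi)\nabla u_n$ up to an error of vanishing energy. Thus there is a recovery sequence vanishing on any given compact subset of $V$.

(b) The potentials $v_n$ have bounded energy and are equicontinuous by Lemma~\ref{equi}. Let $w$ be a continuous competitor. Its truncation to $[t,1-t]$ is constant near each of the two sets. By the last paragraph, $\limsup\cE_n(v_n)\leq(1-2t)^{-2}\cE(w)$. Let $t\to0$. Every limit point of $v_n$ is therefore the minimizer, which is unique, and the energies converge.

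(c) The algebra $\cF\cap C(\T)$ separates points by (b), so it is dense in $C(\T)$.

Let $g_z\in H^1_0(D(z,4r))$ for each site of level $k$. Split the sites into boundedly many families, so that in each family the balls are disjoint and fill at most half of each cube of $\cB_{k-C}$. For one family, $g=\sum|g_z|$ satisfies $\|g\|_{L^1}\leq2\|g-g^{(k-C)}\|_{L^1}$. So Lemma~\ref{ell}(a) gives $\sum\|g_z\|_{L^1}\leq C2^{-k/4}(\sum\cE_n(g_z))^{1/2}$, with $C$ random but independent of $n$ and $k$. In particular,
\begin{equation}\label{small}
|\dv(a_n\nabla g_z)|\leq1\text{ in }D(z,4r)\text{ for all }z\quad\Longrightarrow\quad\sum_z\cE_n(g_z)\leq C2^{-k/2}.
\end{equation}

Let $u_n$ be the Poisson solutions with source $f$. Let $g_z$ have source $f\mathbf 1_{B_z}$, where $B_z$ is the cube of the site. By \eqref{small}, it is enough to show that $u_n-\sum g_z$ is equicontinuous in $n$ for fixed large $k$. Fix a unit ball $O$. For $D(z,4r)\Subset O$ let $p_z\in H^1_0(O)$ have source $f\mathbf 1_{B_z}$. It has bounded energy and is harmonic off $B_z$. By Lemmas~\ref{ell}(d) and~\ref{equi}, it is locally bounded and equicontinuous in $O\setminus B_z$. The function $p_z-g_z$ is its harmonic replacement in $D(z,4r)$, so it is locally equicontinuous in $O$. Finally, $u_n-\sum p_z$ has bounded energy and is harmonic in the concentric ball of radius $1/2$. It is thus locally equicontinuous there.

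(d) The Fourier modes of $h$ have variance comparable to $(1+|\xi|)^{-4}$, so its Cameron--Martin norm is equivalent to that of $H^2$. The smallest shift of $W$ which adds $f/\beta$ to $h$ adds to $h_n$ a function converging uniformly to $f/\beta$. Apply the Cameron--Martin formula to bounded continuous functions of the $Y_n,Y_{n'}$, and pass to the limit.
\end{proof}

\section{Uniqueness in Theorem~\ref{main}}\label{sec:uni}

We prove that $\cE'=\cE$. Densities of sets of levels are taken relative to $4\mathbb N$. Given a finite measure $\nu$, call a level $k$ \emph{doubling} at $x$ if
\[
\nu(D(x,5r))\leq\Lambda\,\nu(D(x,5r/16)),\qquad\Lambda=2^{200}.
\]
These ratios telescope. So if $\liminf_{r\to0}r^{-4}\nu(D(x,r))>0$, then at least $0.9N$ of the first $N$ levels are doubling at $x$, for all large $N$.

\subsection{The two limits are comparable}
The treatment of the scaling constants in the next proof follows an idea of \cite{DG}.

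\begin{lemma}\label{bilip}
There is a deterministic $C$ with $C^{-1}\cE\leq\cE'\leq C\cE$ a.s.
\end{lemma}

\begin{proof}
We may assume that $\rho_k=\lim(\fc_{n'-k}/\fc_{n'})/(\fc_{n-k}/\fc_n)$ exists for all $k$. We claim that if $\{k:\rho_k\leq\rho\}$ has upper density at least $1/2$, then $\cE'\leq C\rho\,\cE$, with $C$ deterministic and independent of $\rho$.

The claim implies the lemma. Indeed, by Proposition~\ref{limit}(b) and uniform integrability, the logarithm of the capacity between $D_2^c$ and $\overline{D_1}$ has mean zero for both limits. So the hypothesis of the claim fails for small $\rho$. Then $\{k:\rho_k>\rho\}$ has upper density at least $1/2$, and the claim with the roles exchanged gives $\cE\leq C\rho^{-1}\cE'$. The other bound is symmetric.

To prove the claim, let first $v$ be a limit potential as in Proposition~\ref{limit}(b). Let $\tilde v$ be its truncation to $[t,1-t]$, and $\nu=\Gamma(v)+t\,\mathrm dx$. Every $x$ has arbitrarily small sites which are good for both sequences, are doubling, and have $\rho_k\leq\rho$. By Vitali's lemma we can select finitely many, as small as we wish, so that the balls $D(x_i,5r_i/16)$ are disjoint and the balls $D(z_i,2r_i)$ cover $\T$.

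Let $m_i$ and $M_i$ be the infimum and supremum of $\tilde v$ on $D(z_i,3r_i)$. Let $\psi_i$ be the equilibrium potential of $\overline{D(z_i,2r_i)}$ in $D(z_i,3r_i)$ for $a_{n'}$. Put
\[
w(x)=\max\{m_i+(M_i-m_i)\psi_i(x):\ x\in D(z_i,3r_i)\}.
\]
If $x\in\partial D(z_i,3r_i)\cap D(z_j,2r_j)$, then $m_i\leq\tilde v(x)\leq M_j$. So $w$ has no jumps and is locally a maximum of $H^1$ functions. Hence $\cE_{n'}(w)\leq\sum(M_i-m_i)^2\cE_{n'}(\psi_i)$. Also $|w-\tilde v|\leq\max(M_i-m_i)$.

If $M_i>m_i$ and the radii are small, then $v_n$ is harmonic in $D(z_i,4r_i)$. Lemma~\ref{ell}(b,d), the maximum principle and \eqref{factor} give
\[
\limsup\,(M_i-m_i)^2\cE_{n'}(\psi_i)\leq C\rho\,\nu(D(x_i,5r_i))\leq C\Lambda\rho\,\nu(D(x_i,5r_i/16)).
\]
Sum over $i$, and let the radii and then $t$ tend to $0$. Lower semicontinuity gives $\cE'(v)\leq C\rho\,\cE(v)$.

Now let $u\in\cF\cap C(\T)$ and $\delta>0$. Choose simple sets with
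\[
\{u\leq(i-1)\delta\}\subset K_0^i\subset\{u\leq i\delta\},\qquad\{u\geq(i+2)\delta\}\subset K_1^i\subset\{u\geq(i+1)\delta\}.
\]
Let $v_i$ be their limit potentials, taken constant if one set is empty. Then $\delta^2\cE(v_i)$ is at most the energy of the truncation of $u$ to $[i\delta,(i+1)\delta]$. These energies sum to at most $\cE(u)$, as one sees by truncating a recovery sequence. Up to a constant, $\delta\sum v_i$ is within $C\delta$ of $u$. Moreover $\Gamma'(v_i)$ and $\Gamma'(v_j)$ have disjoint supports if $|i-j|\geq4$. Letting $\delta\to0$ gives $\cE'(u)\leq C\rho\,\cE(u)$. Proposition~\ref{limit}(c) extends this to $\cF$.
\end{proof}

\subsection{Charging a condenser through a wire}
The next lemma shows that a local change of the coefficient makes any harmonic function produce the equilibrium potential of a small condenser. A \emph{condenser} is a pair of concentric balls $\overline{D(y,\sigma')}\subset D(y,\sigma)$. Write $\|u\|=\cE(u)^{1/2}$. For $f\geq0$ define $S_fu$, up to a constant, by
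\[
\int e^fa\nabla S_fu\cdot\nabla w=\cE(u,w)\quad\text{for all }w .
\]
Then $\|S_fu\|\leq\|u\|$, and $S_fu$ minimizes $\|w-u\|^2+\int(e^f-1)a|\nabla w|^2$.

\begin{lemma}\label{probe}
There is an integer $I$ with the following property. For all $J\in\mathbb N$ and $\epsilon>0$ there are $j\in\mathbb N$, $c>0$, a finite family $\Phi$ of nonnegative functions in $C_c^\infty(\cS)$, and $I$ groups of $J$ condensers in $\cS$. All the condensers are congruent, and those of one group are more than $2^{-j}$ apart.

For $n\geq j$ there is an event of probability at least $1-\epsilon_0/4$, determined by $h_j$ and $h_n$ on $\cS$, on which the following holds. Let $g$ be $M_0$-Lipschitz with $g(0)=0$. Let $a$ be any coefficient on a torus containing $D_4$ which equals $e^ga_n$ on $\cS$. Then:
\begin{enumerate}
\item[(a)] $\beta h_j+g$ oscillates by at most $\epsilon$ on each condenser.
\item[(b)] Let $u$ be harmonic in $D_4$ with $0<\cE(u;D_4)\leq4\Lambda\,\cE(u;D_1)$. There is a group such that, for the equilibrium potential $v$ of any of its condensers, there are $f_1,f_2\in\Phi$ and $b\in\R$ with
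\[
\|S_{f_1}u-S_{f_2}u-bv\|\leq\epsilon\|bv\|,\qquad\|bv\|^2\geq c\,\cE(u;D_4).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We choose deterministic parameters one after another. Each estimate holds outside an event of arbitrarily small probability, uniformly in $n$, $g$ and $u$, and involves only the fields in $\cS$. Besides Lemmas~\ref{ell} and~\ref{equi}, we use one more fact. A polygonal path has a neighbourhood covered by $C2^l$ cubes of $\cB_l$. By Lemma~\ref{det}(c) and \eqref{unif}, this neighbourhood has a cut-off function of expected energy at most $C2^{-(1-2s)l}$. So thin tubes and small balls have small capacity.

\emph{Step 1: two different values.} Let $\cE(u;D_4)=1$. Lemma~\ref{ell}(d) and the maximum principle give $\osc_{D_{7/2}}u\leq C$. By \eqref{cacc} and Lemma~\ref{ell}(b), $\osc_{\partial D_2}u\geq c_0$. Choose $\rho<1/10$ so that $u$ oscillates by at most $c_0/10$ on each $D(x,2\rho)$, $x\in\partial D_2$. Fix a $\rho$-net of $\partial D_2$, with $I$ points. It contains $x_0,x_1$ with $|u(x_0)-u(x_1)|\geq0.8c_0$. The balls of radius $2\rho$ around these two points are disjoint.

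Within distance $\rho/2$ of each point of the net place $J$ points, more than $3\cdot2^{-j}$ apart. They are the centres of one group. The radii $\sigma'\ll\sigma\ll2^{-j}$ are chosen below, and (a) holds for small $\sigma$.

Fix a centre $y$ in the group of $x_0$. Put $H_1=\overline{D(x_1,\rho)}$ and $H_2=H_1\cup\overline{D(y,\sigma')}$. Let $u_i$ be the $\cE$-orthogonal projection of $u$ on the functions constant on $H_i$, normalized to vanish there. The function $u_i-u$ is harmonic off $H_i$, so its oscillation is at most $\osc_{H_i}u$. Hence $|u_i|\leq C$ on $D_{7/2}$, and $b:=u_1(y)$ satisfies $|b|\geq c_0/2$.

\emph{Step 2: $u_1-u_2$ is close to $bv$.} The function $w=u_1-u_2$ has least energy among those equal to $u_1$ on $H_2$, and $vu_1$ is a competitor. Given a small $\epsilon_1>0$, choose $\sigma$ so that $|u_1-b|\leq\epsilon_1|b|$ on $D(y,\sigma)$. By \eqref{cacc}, $\|vu_1-bv\|\leq\epsilon_1\|bv\|$.

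Since $w=0$ on $H_1$, Lemma~\ref{ell}(a,d) gives $|w|\leq C_\sigma\|w\|\leq2C_\sigma\|bv\|$ on $\partial D(y,\sigma)$. This is at most $\epsilon_1|b|$ if $\sigma'$ is small enough. So $w$ changes by at least $(1-2\epsilon_1)|b|$ across the condenser, and $\|w\|\geq(1-2\epsilon_1)\|bv\|$. Therefore
\[
\|w-vu_1\|^2=\|vu_1\|^2-\|w\|^2\leq6\epsilon_1\|bv\|^2 .
\]
For small $\epsilon_1$ we get $\|u_1-u_2-bv\|\leq\frac\epsilon2\|bv\|$. Once $\sigma'$ is fixed, Lemma~\ref{ell}(a) gives $\|bv\|^2\geq c$. It remains to approximate each $u_i$, to any prescribed accuracy, by some $S_fu$.

\emph{Step 3: the wire.} Join $x_1$ to $y$ by a polygonal path $\Sigma$ in $\{3/2<|x|<5/2\}$. Let $O_\tau$ be the $\tau$-neighbourhood of $H_i\cup\Sigma$. It is connected. Let $p$ be the equilibrium potential of $H_i$ in $\{5/4<|x|<3\}$. On that set $|u_i|\leq C(1-p)$, by the maximum principle. Also $\|u_i-u\|\leq\|p(u-u(x_1))\|\leq C$ by \eqref{cacc}.

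For small $t$ let $\psi_1=\min\{1,(2-(1-p)/t)_+\}$. The energy of an equilibrium potential is uniformly distributed over its levels, so $\int u_i^2a|\nabla\psi_1|^2\leq Ct\,\cE(p)$. By Lemma~\ref{equi}, $\psi_1=1$ on the $\tau$-neighbourhood of $H_i$ if $\tau$ is small. Let $\psi_2$ be a cut-off function of small energy for the $\tau$-neighbourhood of $\Sigma$. Then $\tilde u=(1-\max(\psi_1,\psi_2))u_i$ vanishes on $O_\tau$. By \eqref{cacc}, $\|\tilde u-u_i\|\leq\epsilon_2$, where $\epsilon_2$ can be prescribed by choosing $t$ and then $\tau$.

Let $f\geq0$ be smooth, supported in $O_\tau$ and equal to $M$ on $O_{\tau/2}$. Comparing $S_fu$ with $\tilde u$ gives
\[
\|S_fu-u\|^2+(e^M-1)\,\cE(S_fu;O_{\tau/2})\leq\|\tilde u-u\|^2\leq\|u_i-u\|^2+\epsilon_2^2 .
\]
Apply Lemma~\ref{ell}(c) to $S_fu$ minus its mean on $O_{\tau/3}$, with $\chi=1$ near $H_i$ and supported in $O_{\tau/4}$, and use Lemma~\ref{ell}(a). The function $\hat u=S_fu-T$ is constant on $H_i$, and $\|T\|\leq C_\tau e^{-M/2}$. For large $M$,
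\[
\|\hat u-u_i\|^2=\|\hat u-u\|^2-\|u_i-u\|^2\leq2\epsilon_2^2,
\]
and so $\|S_fu-u_i\|\leq2\epsilon_2$. Only finitely many functions $f$ have been used.
\end{proof}

\subsection{The two limits are equal}

\begin{proposition}\label{unique}
Almost surely $\Gamma'=\Gamma$.
\end{proposition}

\begin{proof}
Let $c_*,C_*$ be the best deterministic constants such that $c_*\cE\leq\cE'\leq C_*\cE$ a.s. By Proposition~\ref{limit}(d) the same bounds hold for a dense set of weights, so $c_*\Gamma\leq\Gamma'\leq C_*\Gamma$. If $c_*=C_*$, both equal $1$, since the logarithmic capacities have mean zero. Suppose that $t=c_*/C_*<1$.

\emph{Step 1: good sites.} Let $\delta=t(1-t^{1/8})^2$. Apply Lemma~\ref{probe} with $e^\epsilon\leq t^{-1/4}$, $4\epsilon\leq\sqrt\delta$ and $I2^{-J}\leq\epsilon_0/4$. Transport the condensers and the family $\Phi$ to each site.

Call a condenser at level $k$ \emph{cheap} if its capacity for $e^{\beta h_{k+j,n'}}/\fc_{n'}$ is at most $\sqrt{c_*C_*}$ times its capacity for $e^{\beta h_{k+j,n}}/\fc_n$. Either this inequality or its reverse has probability at least $1/2$. After passing to a subsequence, and exchanging the two sequences if needed, there is a set $\mathcal K$ of levels of upper density at least $1/2$ at which condensers are cheap with probability at least $1/2$, for large $n$. We multiply the second sequence by a constant so that $C_*=1$ and $c_*=t$. Then $\cG=\Gamma-\Gamma'$ is a nonnegative quadratic form with values in measures. We write $\cG(u;V)$ for its mass on $V$, and $\cG(u)$ for its total mass.

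For $k\in\mathcal K$, add two requirements to the event of a site: the event of Lemma~\ref{probe}, and that each group contains a cheap condenser. The condensers of one group are independent, so Lemma~\ref{good} applies.

We also need $|\mathsf N_f|\leq M$ for all $f$ in the family of the site. Along the sites of one point, the copies of a given $f\in\Phi$ have disjoint supports and bounded $H^2$ norms. So any signed sum of the first $N$ of the corresponding $\mathsf N_f$ has variance at most $CN$. Take a union bound over signs and sequences of sites, and apply Borel--Cantelli. For a large deterministic $M$ and all large $N$, the requirement fails for at most $N/20$ of the first $N$ sites of every point.

\emph{Step 2: a local gain.} Fix a bounded source $f_0\neq0$ of mean zero, and let $u_n\to u$ be the Poisson solutions. Let $g_{n,z}$ be $u_n$ minus its harmonic replacement in $D(z,4r)$. Along a further, random, subsequence $\cE_n(g_{n,z})$ has a limit $d_{z,k}$ at every site. By \eqref{small}, $\sum_zd_{z,k}\to0$ as $k\to\infty$.

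Put $m_{z,k}=\Gamma(u)(D(z,r))$. Call a site with $k\in\mathcal K$ \emph{useful} if it is good, satisfies the bound on $\mathsf N_f$, and
\[
0<\Gamma(u)(\overline{D(z,4r)})\leq\Lambda m_{z,k},\qquad d_{z,k}\leq\eta_0m_{z,k}.
\]
Here $\eta_0$ is a small deterministic constant.

At a useful site, apply Lemma~\ref{probe}(b) to $u_n-g_{n,z}$ and to a cheap condenser. As $S_f$ is a contraction, restoring $g_{n,z}$ costs at most $2\|g_{n,z}\|$. For small $\eta_0$ we obtain in the limit
\begin{equation}\label{approx}
\|S_{f_1}u-S_{f_2}u-bv\|\leq2\epsilon\|bv\|,\qquad\|bv\|^2\geq c\,m_{z,k}.
\end{equation}
Here $S_fu$ is the Poisson solution for $e^f\Gamma$ with source $f_0$, and $v$ is the limit potential of the condenser for $\cE$.

Let $v'$ be its limit potential for $\cE'$. Cheapness and Lemma~\ref{probe}(a) give $\cE'(v')\leq t^{1/4}\cE(v)$. Hence $\cG(v')\leq\cE(v')\leq\cE(v)/t$. By the minimality of $v$ and Cauchy--Schwarz,
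\[
\cE(v)=\cE(v,v')=\cE'(v,v')+\cG(v,v')\leq t^{1/8}\cE(v)+\big(\cG(v)\cE(v)/t\big)^{1/2}.
\]
So $\cG(v)\geq\delta\cE(v)$. Now $\cG(\cdot\,;D(z,4r))^{1/2}$ is a seminorm bounded by $\|\cdot\|$, and $v$ is supported in $D(z,4r)$. Thus \eqref{approx} and $f\geq0$ give
\begin{equation}\label{gain}
\sum_{f}\int_{D(z,4r)}e^f\,\mathrm d\cG(S_fu)\geq c\,m_{z,k},
\end{equation}
where the sum is over the family of the site and $c$ is deterministic.

\emph{Step 3: one modification has little global effect.} The measure $\Gamma(u)$ has no atoms. Indeed, at a good site, \eqref{cacc} and Lemma~\ref{ell} bound the energy of a harmonic function in $D(z,2r)$ by $C$ times its energy in the shell. So $\Gamma(u)(\{x\})\leq C\,\Gamma(u)(z+r\overline\cS)+Cd_{z,k}$, and this tends to $0$ along the good sites of $x$.

We have $\|S_fu-u\|^2\leq C\,\Gamma(u)(D(z,4r))$, which therefore tends to $0$ uniformly in $z$. Let $\Omega_\eta=\{\cG(u)\leq\eta\cE(u)\}$ and $\eta'>\eta$. Note that $\cE(u)>0$ and that $\cE(u)$ is integrable. There is an a.s.\ finite $k_0$ such that, on $\Omega_\eta$, the pair $(e^f\Gamma,e^f\Gamma')$ belongs to $\Omega_{\eta'}$ for every $f$ attached to a site of level $k\geq k_0$.

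\emph{Step 4: summing the gains.} Use Proposition~\ref{limit}(d) with $\Psi=\mathbf 1_{\Omega_{\eta'}}\cG(u;D(z,4r))$. By \eqref{gain} and the bounded overlap of the balls, for each $k\in\mathcal K$,
\begin{equation}\label{sum}
\E\Big[\mathbf 1_{\Omega_\eta}\mathbf 1_{k\geq k_0}\sum_{z\text{ useful}}m_{z,k}\Big]\leq C\,\E\big[\mathbf 1_{\Omega_{\eta'}}\cG(u)\big]\leq C\eta'\,\E\big[\mathbf 1_{\Omega_{\eta'}}\cE(u)\big].
\end{equation}
Take $N\to\infty$ so that at least $0.45N$ of the first $N$ levels are in $\mathcal K$. By differentiation of measures, $\Gamma(u)$-a.e.\ $x$ satisfies the density condition for doubling. So eventually at least $0.2N$ of its first $N$ sites are in $\mathcal K$ and meet all the conditions for being useful, except possibly the one on $d_{z,k}$. The sites of level $k$ which violate that condition have $\sum m_{z,k}\leq\eta_0^{-1}\sum d_{z,k}\to0$.

Sum \eqref{sum} over $k\leq4N$, divide by $N$, apply Fatou's lemma, and let $\eta'\downarrow\eta$. We get
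\[
\E[\mathbf 1_{\Omega_\eta}\cE(u)]\leq5C\eta\,\E[\mathbf 1_{\Omega_\eta}\cE(u)].
\]
So $\Omega_\eta$ is null for $\eta=1/(10C)$, a constant independent of $f_0$. By density of the Poisson solutions, $\cE'\leq(1-\eta)\cE$ a.s. This contradicts $C_*=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The two sequences in Proposition~\ref{unique} were arbitrary, so each $Y_n(w,f)$ is Cauchy in probability. By Lemma~\ref{ell}(a), the Green operator differs in norm from its compression to functions constant on the cubes of $\cB_k$ by at most $C_w2^{-k/4}X(\T)$. This gives convergence in operator norm. The convergence is uniform on compact sets of weights, since $\log Y_n$ is $1$-Lipschitz in $\log w$. Hence it holds for random weights.

The limit is unchanged by any Cameron--Martin shift of $W$ which is supported in some $\{t\geq t_0\}$ and leaves $h$ unchanged. These shifts are dense among all those which leave $h$ unchanged, as one checks on each Fourier mode. By the Gaussian zero-one law, applied conditionally on $h$, the limit is a function of $h$. With Proposition~\ref{limit}, this proves (b) and (c).

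Proposition~\ref{limit}(b) holds with continuous weights, by the same proof. So $\Capa_n/\fc_n$ converges in law in $(0,\infty)$, and so does the capacity between $D_1^c$ and $\overline{D_{1/2}}$ for $e^{-\beta h_1}a_{n+1}$. By scaling, the latter has the law of $\Capa_n/(4\fc_{n+1})$. Therefore $\fc_{n+1}/\fc_n$ converges. Since $\fc_n\asymp1/L_n$, the limit is $2^{\theta-2}$, and $Q=\theta(\beta)/\beta$.

This function is continuous, and it tends to $\infty$ at $0$ and to $\sqrt8$ at $\beta_c$. Finally, $|\log\fc_n(\beta')-\log\fc_n(\beta)|\leq|\beta'-\beta|\,\E\max|h_n|$. So for $\beta<\beta'<\beta_c$,
\[
\theta(\beta')\leq\theta(\beta)+\sqrt8(\beta'-\beta)<\beta'Q(\beta),
\]
and $Q$ is strictly decreasing.
\end{proof}

\section{Proof of Theorem~\ref{diff}}\label{sec:diff}

For $\beta=\beta(\gamma)$, condition \eqref{pair} is equivalent to $\beta<\gamma$. This holds because $Q\leq2/\beta+\beta/2<4/\beta+\beta/2$, and $4/x+x/2$ decreases on $(0,\sqrt8)$.

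\begin{lemma}\label{trace}
There are $p\in(0,1/2)$, $c>0$ and a tight family $T_n$ such that
\begin{equation}\label{tr}
\int|u-u^{(k)}|^{2p}\,\mathrm d\mu_n\leq T_n2^{-ck}\cE_n(u)^p\quad\text{for all }u,k .
\end{equation}
Moreover, for $B\in\cB_k$, the probability of the event
\begin{equation}\label{trloc}
\int_B|u-u_B|^{2p}\,\mathrm d\mu_n\leq\mu_n(B)\big(2^{3k}\cE_n(u;B)\big)^p\quad\text{for all }u
\end{equation}
tends to $1$ as $k\to\infty$, uniformly in $n\geq k$.
\end{lemma}

\begin{proof}
Let $\epsilon>0$ be small, $p=\epsilon/(1+\epsilon)$, and $y_k=\sum_{B\in\cB_k}\mu_n(B)^{1+\epsilon}(2^{2k}R(B))^\epsilon$. By \eqref{haar} and H\"older's inequality,
\[
\int|u^{(k+1)}-u^{(k)}|^{2p}\,\mathrm d\mu_n\leq y_k^{1-p}\cE_n(u)^p .
\]
By Theorem~\ref{main}(a), $\fc_n/\fc_{n-k}\leq C_\eta2^{(\theta-2+\eta)k}$ for $\eta>0$ and $k\leq n$. Separate $h_k$ from $h_{k,n}$. The factors coming from $h_{k,n}$ have bounded expectation, by H\"older's inequality and the moment bounds for $\mu_{n-k}$ and $R_{n-k}$. So \eqref{gauss} gives $\E y_k\leq C2^{\zeta k}$, where
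\begin{align*}
\zeta&=4-(1+\epsilon)\big(4+\tfrac{\gamma^2}2\big)+\epsilon(\theta+\eta)+\tfrac12\big(\gamma+\epsilon(\gamma-\beta)\big)^2\\
&=\epsilon\big(\theta+\eta-4-\beta\gamma+\tfrac{\gamma^2}2\big)+O(\epsilon^2).
\end{align*}
By \eqref{pair}, $\zeta<0$ for small $\eta$ and $\epsilon$. For $k>n$ the bound is $C2^{\zeta n-2\epsilon(k-n)}$. Summing over the levels proves \eqref{tr}.

The same argument in $\Box$ shows that the best constant in \eqref{trloc} is tight for $k=0$, because $\mu(\Box)>0$. By scaling, the best constant at level $k$ is at most a tight factor times
\[
2^{(2+s)k}\exp\big(-\beta\min_Bh_k+\tfrac\gamma p\osc_Bh_k\big).
\]
This is less than $2^{3k}$ with probability tending to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{diff}]
Add $T_n$, $\mu_n$ and the indicators of \eqref{trloc} to the list in Section~\ref{sec:lim}. Since the Green operators and the measures converge in probability, it suffices to prove $\mathbf P_n\to\mathbf P$ a.s.\ in that coupling.

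\emph{The form on $L^2(\mu)$.} The measure $\mu$ does not charge the faces of dyadic cubes. So by \eqref{tr}, for $u\in\cF$ the functions $u^{(k)}$ converge in $\mu$-measure to a trace $\tilde u$, at a rate controlled by $\cE(u)$. Moreover, if $u_n\to u$ with bounded energy, then
\begin{equation}\label{joint}
\int F(x,u_n(x))\,\mathrm d\mu_n\to\int F(x,\tilde u(x))\,\mathrm d\mu\quad\text{for bounded continuous }F .
\end{equation}
In particular the trace commutes with Lipschitz maps.

The trace is injective. Suppose that $\tilde u=0$, and call $B\in\cB_k$ regular if \eqref{trloc} holds for all large $n$. Using a recovery sequence, we get $\sum_{B\text{ regular}}|B|u_B^2\leq2^{-k}\cE(u)$. Along a subsequence of $k$ the proportion of regular cubes tends to $1$ a.s. Hence $u=0$.

Thus $\cE$ defines a Markovian form on the traces which lie in $L^2(\mu)$. It is closed. Indeed, if $\tilde u_j\to g$ in $L^2(\mu)$ with bounded energy, then a subsequence of $u_j$ converges in $L^1$ modulo constants, and the traces converge in $\mu$-measure. So $g$ is a trace, with energy at most $\liminf\cE(u_j)$.

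By Proposition~\ref{limit}(a,c) and truncation, the form is strongly local and regular, with core $\cF\cap C(\T)$. It contains the constants, with zero energy. It is therefore the form of a conservative diffusion \citep{FOT}.

\emph{Finite-dimensional distributions.} Let $G^n_\alpha,G_\alpha$ be the resolvents and $P^n_t,P_t$ the semigroups. For continuous $g$, the function $G^n_\alpha g$ is bounded by $\|g\|_\infty/\alpha$ and minimizes $\cE_n(u)+\int(\alpha u^2-2gu)\,\mathrm d\mu_n$. By $\Gamma$-convergence and \eqref{joint}, it is a recovery sequence for $G_\alpha g$, and $\int gG_\alpha^ng\,\mathrm d\mu_n\to\int gG_\alpha g\,\mathrm d\mu$.

So the spectral measures converge. By polarization, $\|P^n_tg-\phi\|_{L^2(\mu_n)}\to\|P_tg-\phi\|_{L^2(\mu)}$ for all continuous $\phi$. Approximating $P_tg$ by such $\phi$ and iterating gives convergence of the finite-dimensional distributions.

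\emph{Tightness of the paths.} Let $X^n$ have law $\mathbf P_n$. Let $v_n\to v$ be potentials as in Proposition~\ref{limit}(b). Countably many such $v$ separate points, so it is enough to show that $v_n(X^n)$ is tight.

Put $w_n=v_n-\alpha G_\alpha^nv$. It is a recovery sequence, so $\cE_n(w_n)+\|w_n\|^2_{L^2(\mu_n)}$ tends to $0$ as $n\to\infty$ and then $\alpha\to\infty$. The maximal inequality of \cite{KV} for stationary reversible processes bounds $\mathbf P_n(\sup_{t\leq T}|w_n(X^n_t)|>\epsilon)$ by $C_T/\epsilon$ times the square root of this quantity. It therefore suffices to treat $G^n_\alpha v(X^n)$.

This process is a martingale, bounded on bounded time intervals, plus the uniformly Lipschitz process $\int_0^t(\alpha G_\alpha^nv-v)(X^n_s)\,\mathrm ds$. By \eqref{joint} and approximation of $G_\alpha v$ by continuous functions, the martingale converges in finite-dimensional distributions to its analogue for $\mathbf P$, which is continuous. For uniformly integrable martingales with a continuous limit, this implies weak convergence \citep{Ald}.
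\end{proof}

\section{Appendix}

Parts (d) and (e) of Lemma~\ref{ell} follow the arguments of De Giorgi and Moser. For these arguments under coarse-grained ellipticity assumptions, see \cite{AADKM}. It matters here that $R$ and $\hA$ are multiplied in the same cube before the maximum is taken, so that thick points cost nothing.

\begin{proof}[Proof of Lemma~\ref{ell}]
(a) By \eqref{haar} and H\"older's inequality, on a union of dyadic cubes in $V$,
\[
\|u^{(k+1)}-u^{(k)}\|_{L^{4/3}}\leq2^{-k}\Big(\sum_B|B|R(B)^2\Big)^{1/4}\cE(u;V)^{1/2}\leq2^{-k/4}\big(X(V)\cE(u;V)\big)^{1/2}.
\]
Sum over the levels. At a fixed level, compare the averages on adjacent cubes through a cube of $\cB_k^+$ containing both.

(b) Take the maximum of finitely many $\psi_B$.

(c) Let $B^*$ denote the parent of $B$. Put $T=\chi g-w$, where
\[
w=\sum_{B\in\cB_k}g_B\,c_{B,\nabla\chi}+\sum_{l>k}\sum_{B\in\cB_l}(g_B-g_{B^*})\,c_{B,\nabla\chi}.
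\]
The $L^1$ bound follows from Lemma~\ref{det}(d). We have $\nabla T-\chi\nabla g=g\nabla\chi-\nabla w$. This is the same sum with $c_{B,\nabla\chi}$ replaced by $\mathbf 1_B\nabla\chi-\nabla c_{B,\nabla\chi}$. By Lemma~\ref{det}(d) and \eqref{haar}, its norm in $L^2(a\,\mathrm dx)$ is at most $C\|\chi\|_{C^2}$ times
\[
\big(2^{4k}\max_{\cB_k}\hA\big)^{1/2}\|g\|_{L^1(V)}+\sum_{l\geq k}2^{-l}\big(\max_{\cB_l}R\hA\big)^{1/2}\cE(g;V)^{1/2}.
\]

(d) Take concentric balls of radii $\rho<\rho'$ in $V$, denoted $D_\rho$ and $D_{\rho'}$. Let $0\le\chi\le1$ pass from $1$ to $0$ in the middle third of the shell between them. Test the subsolution $g$ with $T_+$, where $T$ is given by (c). Since $T=g$ on $D_\rho$,
\[
\cE(g;D_\rho)\leq\cE(g;D_{\rho'})^{1/2}\Big(\int a|\nabla T-\chi\nabla g|^2\Big)^{1/2}.
\]
Let $2^k$ be a large multiple of $(\rho'-\rho)^{-8}$. For some absolute exponent $q$ we get
\[
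\cE(g;D_\rho)\leq\tfrac12\cE(g;D_{\rho'})+C(\rho'-\rho)^{-q}\|g\|^2_{L^1(D_{\rho'})}.
\]
Iterating along geometrically converging radii removes the first term on the right. Together with the estimate in the proof of (a), this gives
\[
\|g\|_{L^{4/3}(D_\rho)}\leq C(\rho'-\rho)^{-q}\|g\|_{L^1(D_{\rho'})}.
\]
Let $y_i$ be the integral of $(g-t(1-2^{-i}))_+$ over the ball of radius $\rho(1+2^{-i})/2$. The last bound and the inequalities of H\"older and Markov give $y_{i+1}\leq C^{i+1}t^{-1/4}y_i^{5/4}$. So $y_i\to0$ when $t$ is a large multiple of $y_0$. A covering argument proves the first claim. For the second, apply it to $|u-u_{V''}|$ with $V'\Subset V''\Subset V$, and use (a).

(e) Take $V'\Subset V''\Subset V$ and a cut-off function $\psi$ for $V''$ as in (b). Testing the supersolution $u$ with $\psi^2/(u+\epsilon)$ gives $\cE(\log(u+\epsilon);V'')\leq4\cE(\psi)$. The subsolution $g=(-\log(u+\epsilon))_+$ vanishes on a quarter of $V'$. By (a) and (d) it is bounded on $V'$, uniformly in $\epsilon$.
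\end{proof}

\end{document}
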